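\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\def\R{{\bf R}}
\def\p{\partial}
\def\cH{{\cal H}}
\def\cD{{\cal D}}
\def\cP{{\cal P}}
\def\cJ{{\cal J}}
\def\cA{{\cal A}}
\def\cX{{\cal X}}

\begin{document}

\begin{center}
{\Large\bf Stability of special holonomy compactifications with at least four large space dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The product of Minkowski space $\R^{1+n}$ with a compact Ricci-flat manifold of special holonomy is shown to be nonlinearly stable for the vacuum Einstein equations when $n\geq 4$. This was previously known for $n\geq 9$. The new range includes Calabi-Yau and K3 compactifications of total dimension $10$ or $11$. The case $n=3$ is not treated.
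\end{abstract}

\section{Introduction}

Since the work of Candelas, Horowitz, Strominger, and Witten \cite{CHSW}, the basic model of a universe with hidden dimensions has been the product of Minkowski space $\R^{1+n}$ with a compact manifold $K$ of special holonomy. Such a product solves the vacuum Einstein equations, and one would like to know whether it survives small perturbations. Penrose \cite{P} argued that it should not, and that the hidden dimensions would form singularities. Andersson, Blue, Wyatt, and Yau \cite{ABWY} showed that it does survive if $n\geq 9$, and left the lower dimensions open. When $K$ is not flat, their theorem needs a total dimension of at least $14$, so it does not reach the dimensions $10$ and $11$ of string theory and M-theory.

\medskip
The difficulty comes from the moduli of $K$. They propagate as massless waves and decay slowly, while the curvature of $K$ produces quadratic interactions between them which contain no space-time derivative. For $n=4$, the model equation $\Box z=z^2$ has small solutions which blow up \cite{YZ}. We remove these interactions with the device used by Fei, Phong, Picard, and Zhang \cite[\S 5, \S 6.1]{FPPZ} for the Type IIA flow. They compare the flow with a corrected stationary point having the same harmonic projection, so that the difference lies where the linearized operator has a spectral gap. Here this correction is made separately on the fibre over each point of $\R^{1+n}$. The harmonic projection is then no longer conserved, but it solves a wave equation from which the dangerous terms are absent.

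\medskip
Our setting is as follows. Let $(K,k)$ be a closed connected Ricci-flat manifold, and let $L_k=\nabla^*\nabla-2\mathring R$ be its Lichnerowicz Laplacian on symmetric $2$-tensors. The metric $k$ is {\it linearly stable} if $L_k\geq0$. It is {\it integrable} if every element of $\ker L_k$ is the initial velocity of a smooth curve of Ricci-flat metrics starting at $k$. Put
$$\hat\gamma=dx^2+k\ \hbox{ on }\R^n\times K,\qquad \hat g=-dt^2+\hat\gamma\ \hbox{ on }\R^{1+n}\times K .$$
A tensor $f$ on $\R^n\times K$ is a family of sections of a fixed bundle over $K$, indexed by $x\in\R^n$. Write $f=f^\parallel+f^\perp$, where $f^\parallel(x)$ is the $L^2(K)$ projection of $f(x)$ on the parallel sections. Given an integer $N$, set $\langle x\rangle=(1+|x|^2)^{1/2}$ and, for $m\leq N+1$,
\begin{equation}\label{norm}
\|f\|_{\cX^m}=\sum_{|J|\leq m}\big\|\langle x\rangle^{N+\frac34-m+|J|}\p_x^Jf^\parallel\big\|_{L^2}+\big\|\langle x\rangle^{N+\frac34}f^\perp\big\|_{H^m}.
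\end{equation}
The norm $\cX^{N+1}$ allows the tail $|x|^{2-n}$ which carries the mass.

\begin{theorem}\label{main}
Let $n\geq4$, and let $(K,k)$ be linearly stable and integrable. There are an integer $N$ and constants $\epsilon_0,C>0$ with the following property. Let $(\gamma,\kappa)$ be a smooth solution of the vacuum constraint equations on $\R^n\times K$ with
\begin{equation}\label{small}
\|\gamma-\hat\gamma\|_{\cX^{N+1}}+\|\kappa\|_{\cX^N}\leq\epsilon\leq\epsilon_0 .
\end{equation}
Then its maximal globally hyperbolic vacuum development is causally geodesically complete. It is given by a smooth metric $g$ on $\R^{1+n}\times K$ which satisfies
$$\sum_{j\leq2}|\hat\nabla^j(g-\hat g)|\leq\frac{C\epsilon}{(1+|t|+|x|)^{\frac{n-1}2-\frac38}},\qquad
|\p_{t,x}g|\leq\frac{C\epsilon}{(1+|t|+|x|)^{\frac{n-1}2}},$$
where $\hat\nabla$ is the connection of $\hat g$ and norms are taken with $dt^2+\hat\gamma$.
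\end{theorem}

Special holonomy supplies both hypotheses, and we obtain:

\begin{theorem}\label{holonomy}
Let $(K,k)$ be a closed connected oriented manifold whose universal cover carries a nonzero parallel spinor. Then $\R^{1+n}\times K$ is stable, in the sense of Theorem \ref{main}, for every $n\geq4$. In particular this holds for $\R^{1+4}\times X$ with $X$ a Ricci-flat K\"ahler $3$-fold, and for $\R^{1+5}\times{\rm K3}$ and $\R^{1+6}\times{\rm K3}$.
\end{theorem}

The closest earlier result is that of \cite{ABWY}. Besides $n\geq9$, it requires the data to agree with the product of Schwarzschild and $K$ outside a compact set, which we do not assume. Flat fibres have been treated in lower dimensions. For $n=3$, Wyatt \cite{Wy} considered tori and perturbations independent of the fibre variables, and Huneau, Stingo, and Wyatt \cite{HSW} proved stability for $K=S^1$ without symmetry. For flat fibres the harmonic modes are parallel, and the interactions described above do not occur. The case of a curved fibre with $n=3$ is not settled by the present paper, and as far as we know it remains open.

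\medskip
We now describe the proof. In \S\ref{reduced} we fix the wave gauge. The linearized equation is $\Box h-Lh=0$, where $L\geq0$ is an elliptic operator on $K$. Let $\cH=\ker L$, and let $\Pi$ be the $L^2(K)$ projection on $\cH$. In \S\ref{pert} we show that every small element of $\cH$ is the harmonic projection of an exact solution:

\begin{theorem}\label{family}
Let $k$ be linearly stable and integrable, and let $m\geq2$. There is a real analytic map $\Psi$ from a neighborhood of $0$ in $\cH$ to $C^m\cap\cH^\perp$, with $\Psi(0)=0$ and $D\Psi(0)=0$, such that
$$\Phi(z)=\hat g+z+\Psi(z)$$
is a solution of the reduced equations (\ref{red}) independent of $(t,x)$. If $z$ is parallel, then $\Psi(z)=0$.
\end{theorem}

In \S\ref{est} we write $g=\Phi(z)+w$ with $z=\Pi(g-\hat g)$. Every nonlinear term then contains $w$ or a space-time derivative. An energy estimate, in which the kinetic energy is that of $g$ and the potential energy is that of $w$, controls these quantities with no loss of derivatives. A separate weighted estimate controls $z$. This proves Theorem \ref{main}. Theorem \ref{holonomy} is deduced in \S\ref{app}.

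\medskip
Several tools are borrowed. The correction of the reference point in \cite{FPPZ} follows \v Se\v sum \cite{S}, and time-dependent versions of it appear in \cite{AM,KP}. Commuting vector fields and hyperboloids are due to Klainerman \cite{K1,K2}, and were applied to wave and Klein-Gordon systems in gravity in \cite{LM,ABWY}. The exterior weight and the Hardy inequalities are those of Lindblad and Rodnianski \cite{LR}. The averaging in time in Lemma \ref{pointwise} is in the spirit of \cite{MTT}.

\section{The reduced Einstein equations}\label{reduced}

\subsection{Preliminaries}

Greek indices refer to $\R^{1+n}$, capital indices to $K$, and $a,b,\dots$ to both. We write $\p$ for derivatives in $(t,x)$, $\nabla$ for the connection of $k$, $y$ for a point of $K$, $r=|x|$, and $\Box=-\p_t^2+\Delta_x$. A symmetric $2$-tensor on $\R^{1+n}\times K$ is viewed as a function of $(t,x)$ with values in the sections of
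$${\cal V}=S^2(\R^{1+n})^*\oplus\big((\R^{1+n})^*\otimes T^*K\big)\oplus S^2T^*K\ \longrightarrow\ K .$$
We give ${\cal V}$ the positive definite metric defined by $k$ and the Euclidean metric. Let $L$ act by $\nabla^*\nabla$ on the first two summands and by $L_k$ on the third. Then $\cH=\ker L$ consists of constants, parallel $1$-forms, and $\ker L_k$. Since $L\geq0$,
\begin{equation}\label{gap}
C^{-1}\|U\|^2_{H^1(K)}\leq\langle LU,U\rangle_{L^2(K)}\leq C\|U\|^2_{H^1(K)}\quad\hbox{for }U\perp\cH .
\end{equation}

The operator $\Lambda=(1+L)^{1/2}$ commutes with $L$ and $\Pi$, and $\|\Lambda^jf\|_{L^2}$ is equivalent to $\|f\|_{H^j}$. By \cite{See}, $\Lambda$ is a pseudodifferential operator of order one with scalar principal symbol. Hence there is an integer $m_0$ such that, if $P$ is one of the operators $a$, $a^A\nabla_A$, $a^{AB}\nabla_A\nabla_B$, of order $l=0,1,2$, then
\begin{equation}\label{calderon}
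\|[\Lambda,P]f\|_{L^2(K)}\leq C\|a\|_{C^{m_0}(K)}\|f\|_{H^l(K)} .
\end{equation}

Let $Z$ range over the fields $\p_\alpha$, $x_i\p_j-x_j\p_i$ and $t\p_i+x_i\p_t$, acting on components. They commute with $\Box$ and with operators on $K$, and $[Z,\p_\alpha]$ is a constant combination of the $\p_\beta$. Define the following function of $(t,x)$:
$$|f|_m=\sum_{|I|+j\leq m}\|Z^If(t,x,\cdot)\|_{H^j(K)} .$$
Fix $N$ so large that
$$N_0:=N-n-1\ \geq\ \frac N2+\dim K+m_0+3 .$$
In each term of the Leibniz rule, all factors but one carry at most half of the derivatives, and these can be estimated in $L^\infty(K)$. Thus for $m\leq N$,
\begin{equation}\label{tame}
|ff'|_m\leq C\big(|f|_m|f'|_{N_0}+|f|_{N_0}|f'|_m\big),\qquad |a(y,f)|_m\leq C|f|_m ,
\end{equation}
where in the second inequality $a$ is smooth, $a(y,0)=0$, and $|f|_{N_0}$ is small. Throughout, $C$ depends only on $n$ and $(K,k)$.

\subsection{The wave gauge and the linearization}

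Put $h=g-\hat g$ and $W^c=g^{ab}(\Gamma^c_{ab}-\hat\Gamma^c_{ab})$. The wave gauge $W=0$ says that the identity is a harmonic map from $g$ to $\hat g$. The reduced equations are $-2{\rm Ric}(g)+{\cal L}_Wg=0$. Explicitly (see \cite[Lemma 2.1]{Shi}, where the signature plays no role),
\begin{equation}\label{red}
g^{ab}\hat\nabla_a\hat\nabla_bh+{\cal C}(g)+Q(g)(\hat\nabla h,\hat\nabla h)=0 .
\end{equation}
Here $Q$ is a quadratic form made of contractions with $g$ and $g^{-1}$, and
$${\cal C}(g)_{cd}=-g^{ab}g_{ce}\hat g^{ef}\hat R_{dafb}-g^{ab}g_{de}\hat g^{ef}\hat R_{cafb}.$$
The part of (\ref{red}) without space-time derivatives is
$$\cP(g)=g^{AB}\nabla_A\nabla_Bg+{\cal C}(g)+Q(g)(\nabla g,\nabla g).$$
Since $k$ is Ricci-flat, $\cP(\hat g)=0$ and $D\cP(\hat g)=-L$. A parallel symmetric tensor $p$ on $K$ commutes with the curvature, so $p^{AB}R_{DAFB}=p_D^A{\rm Ric}_{AF}=0$. Therefore
\begin{equation}\label{par}
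\cP(\hat g+z)=0\quad\hbox{if $z$ is small and parallel,}
\end{equation}
and all parallel sections lie in $\cH$.

Given $(\gamma,\kappa)$, we prescribe at $t=0$ that $g=-dt^2+\gamma$ and that the spatial part of $\p_tg$ is $2\kappa$. The remaining components of $\p_tg$ are determined by $W=0$, and they are linear in $\kappa$ and $\hat\nabla\gamma$ with coefficients smooth in $\gamma$. It is classical \cite{CB} that, when the constraints hold, the solution of (\ref{red}) with these data has $W=0$, and hence is Ricci-flat, on its domain of dependence.

\section{Perturbations of the product metric}\label{pert}

In this section we prove Theorem \ref{family}. Let $\mathfrak t$ be the space of parallel vector fields of $k$.

\begin{lemma}\label{curve}
For each $\phi\in\ker L_k$ there is a curve $k_\lambda$ of Ricci-flat metrics, with $k_0=k$ and initial velocity $\phi$, such that the identity $(K,k_\lambda)\to(K,k)$ is harmonic and every element of $\mathfrak t$ is a Killing field of $k_\lambda$.
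\end{lemma}

\noindent{\it Proof:} The trace and the divergence intertwine $L_k$ with $\nabla^*\nabla$. So ${\rm tr}\,\phi$ is constant and ${\rm div}\,\phi$ is parallel. A divergence is orthogonal to the parallel $1$-forms, hence ${\rm div}\,\phi=0$.

Let $k'_\lambda$ be a Ricci-flat curve with velocity $\phi$, and let $\tau_\lambda(f)$ be the tension field of a map $f:(K,k'_\lambda)\to(K,k)$. For $f=\exp\xi$, consider the equation
$$\tau_\lambda(f)=Y\circ f,\qquad Y\in\mathfrak t .$$
Its linearization in $(\xi,Y)$ at the origin is $-\nabla^*\nabla\xi-Y$, which is surjective with kernel $\mathfrak t\times\{0\}$. By the implicit function theorem, the small solutions are parametrized by $\lambda$ and the $\mathfrak t$-component of $\xi$. Since $Y$ is parallel, integration by parts gives $\int\langle\tau_\lambda(f),Y\circ f\rangle\,dV_{k'_\lambda}=0$. Thus $Y=0$, and these solutions are harmonic maps.

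Let $f_\lambda$ be the solution with $\xi\perp\mathfrak t$. It has zero velocity at $\lambda=0$, because $\p_\lambda\tau_\lambda({\rm id})|_{\lambda=0}=-{\rm div}\,\phi+\frac12\nabla{\rm tr}\,\phi=0$. The flows of $\mathfrak t$ are isometries of $k$, so the maps $\exp(X)\circ f_\lambda$ with $X\in\mathfrak t$ are harmonic. By the parametrization above, they are all the harmonic maps near the identity.

Set $k_\lambda=(f_\lambda)_*k'_\lambda$. The flow of a Killing field of $k_\lambda$ consists of harmonic maps $(K,k_\lambda)\to(K,k)$, so this field lies in $\mathfrak t$. By Bochner's theorem, the Killing fields of $k_\lambda$ and of $k$ both form spaces of dimension $b_1(K)$. Hence the two spaces coincide. Q.E.D.

\medskip
\noindent{\it Proof of Theorem \ref{family}.} The map $\cP$ is real analytic from a neighborhood of $\hat g$ in $C^{m,1/2}$ to $C^{m-2,1/2}$, and $L$ is invertible on $\cH^\perp$. So for small $z\in\cH$ there is a unique small $\Psi(z)\perp\cH$ with
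$$(1-\Pi)\cP(\hat g+z+\Psi(z))=0 .$$
The map $\Psi$ is analytic, with $\Psi(0)=0$ and $D\Psi(0)=0$. By (\ref{par}) and uniqueness, it vanishes on parallel sections. It remains to show that the analytic map ${\cal O}(z)=\Pi\cP(\Phi(z))$ is zero.

An element $z_0\in\cH$ consists of a constant matrix $G_{\alpha\beta}$, vector fields $X_\alpha\in\mathfrak t$, and $\phi\in\ker L_k$. With $k_\lambda$ from Lemma \ref{curve} and $\eta$ the Minkowski metric, put
$$g_\lambda=(\eta+\lambda G)_{\alpha\beta}dx^\alpha dx^\beta+k_\lambda\big(dy+\lambda X_\alpha dx^\alpha,\ dy+\lambda X_\beta dx^\beta\big).$$
This metric is independent of $(t,x)$ and has velocity $z_0$ at $\lambda=0$. The $X_\alpha$ are commuting Killing fields of $k_\lambda$. So $g_\lambda$ is the pullback of the product $(\eta+\lambda G)+k_\lambda$ by the map $\Xi$ which fixes the $x^\alpha$ and sends $y$ to $\exp(\lambda x^\alpha X_\alpha)y$. In particular $g_\lambda$ is Ricci-flat.

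The map $\Xi^{-1}$ from this product to $\hat g$ is harmonic. Indeed, for fixed $x^\alpha$ it is a harmonic map followed by an isometry of $k$. For fixed $y$ it is totally geodesic, since the $X_\alpha$ are parallel. Hence $W(g_\lambda)=0$ and $\cP(g_\lambda)=0$.

By uniqueness, $g_\lambda=\Phi(z_\lambda)$ with $z_\lambda=\lambda z_0+o(\lambda)$, and ${\cal O}(z_\lambda)=0$. If ${\cal O}$ were not zero, its lowest order homogeneous part would therefore vanish at every $z_0$, which is absurd. Q.E.D.

\section{Estimates and global existence}\label{est}

\subsection{Evolution of the corrected difference}

Take $m=N+3$ in Theorem \ref{family}. For a solution $g=\hat g+h$ of (\ref{red}) close to $\hat g$, define
$$z(t,x)=\Pi h(t,x,\cdot),\qquad w=g-\Phi(z),\qquad q=g^{-1}-\hat g^{-1}.$$
Then $h=z+\Psi(z)+w$ and $w\perp\cH$. The quantities controlled by the energy, and the size of the error terms, will be measured by
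$$B_m=|\p h|_m+|w|_m+|\nabla w|_m,\qquad M_m=|z|_mB_{N_0}+(|z|_{N_0}+B_{N_0})B_N .$$
Note that $|\p z|_m\leq CB_m$, and that $M_m$ contains no product of two undifferentiated factors $z$. Finally, set
$$\cA(V,U)=q^{\alpha\beta}\p_\alpha\p_\beta V+2q^{\alpha A}\nabla_A\p_\alpha V+q^{AB}\nabla_A\nabla_BU .$$

\begin{lemma}\label{evolution}
Assume that $|z|_{N_0}+B_{N_0}$ is small, and let $V=\Lambda^jZ^Ih$ and $U=\Lambda^jZ^Iw$. Then, at each $(t,x)$,
\begin{eqnarray}
\|\Box V-LU+\cA(V,U)\|_{L^2(K)}&\leq& CM_N\quad\ \ \hbox{ if }|I|+j\leq N,\label{top}\\
\|\Box V-LU\|_{L^2(K)}&\leq& CM_{N-1}\quad\hbox{if }|I|+j\leq N-1.\label{low}
\end{eqnarray}
\end{lemma}

\noindent{\it Proof:} Let ${\bf b}=(\p h,w,\nabla w)$. We call a term admissible if it has the form $a(y,z,{\bf b})\cdot{\bf b}$ with $a(y,0,0)=0$. The terms of $Q$ which contain $\p h$ are admissible, because $\nabla h=\nabla\Phi(z)+\nabla w$ and $\nabla\Phi(0)=0$. Next we use the identity $\cP(\Phi(z))=0$ to write
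$$\cP(g)=\cP(\Phi(z)+w)-\cP(\Phi(z))=-Lw+q^{AB}\nabla_A\nabla_Bw+\hbox{admissible terms}.$$
The second equality is the mean value theorem, with $D\cP(\hat g)=-L$. So (\ref{red}) becomes
\begin{equation}\label{system}
\Box h-Lw+\cA(h,w)=F,
\end{equation}
with $F$ admissible. By (\ref{tame}), $|F|_m\leq CM_m$ for $m=N-1,N$, and $|q|_m\leq C(|z|_m+B_m)$. It follows that $|\cA(h,w)|_{N-1}\leq CM_{N-1}$, which gives (\ref{low}).

For (\ref{top}) we must estimate $\Lambda^jZ^I\cA(h,w)-\cA(V,U)$. Suppose first that $j$ is even. Then $\Lambda^j$ is a differential operator with scalar principal symbol. By the Leibniz rule, the difference is a sum of products of a derivative of $q$ of order $p\leq N$ and a derivative of ${\bf b}$ of order $p'\leq N$, with $p+p'\leq N+1$. Each product is bounded by $C(|q|_NB_{N_0}+|q|_{N_0}B_N)\leq CM_N$.

If $j$ is odd, the terms coming from $Z^I$ are estimated in $H^j(K)$ in the same way. For the others, let $P$ be one of $q^{\alpha\beta}$, $q^{\alpha A}\nabla_A$, $q^{AB}\nabla_A\nabla_B$, and write
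$$[\Lambda^j,P]=\Lambda[\Lambda^{j-1},P]+[\Lambda,P]\Lambda^{j-1}.$$
The first term requires the $H^1$ norm of an even commutator, which consists of the same products as before. By (\ref{calderon}), the second contributes at most $C|q|_{N_0}B_N$. Q.E.D.

\subsection{The initial data and the continuity argument}

We use the weights
$$\rho=1+t+r,\qquad \nu=1+|t-r|,\qquad \mu=\begin{cases}\nu^{3/4}&r\geq t,\\ 1&r\leq t.\end{cases}$$

\begin{lemma}\label{data}
Under (\ref{small}), we have at $t=0$
$$\|\mu B_N\|_{L^2(\R^n)}+\|\nu^{-1/4}|z|_N\|_{L^2(\R^n)}\leq C\epsilon .$$
\end{lemma}

\noindent{\it Proof:} We claim that
\begin{equation}\label{jets}
\|\p_t^jh(0)\|_{\cX^{N+1-j}}\leq C\epsilon,\qquad 0\leq j\leq N+1 .
\end{equation}
The weighted Sobolev inequality shows that low order derivatives satisfy $|\p^Jh^\parallel|\leq C\epsilon\langle x\rangle^{-|J|}$, while low order derivatives of $h^\perp$ are $O(\epsilon\langle x\rangle^{-N-3/4})$, whenever the corresponding norms in (\ref{jets}) are bounded. The cases $j=0,1$ follow from (\ref{small}) and the choice of gauge data.

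For $j\geq2$, solve (\ref{red}) for $\p_t^2h$, differentiate, and argue by induction. Write each coefficient as its value at $\hat g+h^\parallel$ plus a multiple of $h^\perp$. Since $\nabla h=\nabla h^\perp$ and $\cP(\hat g+h^\parallel)=0$, the terms of the equation are of two kinds. The first are parallel expressions in $h^\parallel$ containing exactly two space-time derivatives. These have the required decay, since each derivative gains a factor $\langle x\rangle^{-1}$. The second contain $h^\perp$ or one of its derivatives as a factor. These inherit the weight $\langle x\rangle^{N+3/4}$, which is the largest weight in (\ref{norm}). This proves (\ref{jets}).

At $t=0$, $Z^I$ is a sum of terms $p_J(x)\p^J$ with $\deg p_J\leq|J|\leq|I|$. So (\ref{jets}) gives the bounds for $\p h$ and $z$. Since $\Psi(h^\parallel)=0$, we have
$$w=(1-\Pi)h^\perp-\big(\Psi(h^\parallel+\Pi h^\perp)-\Psi(h^\parallel)\big).$$
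Thus $w$ is of the second kind, which gives the bounds for $w$ and $\nabla w$. Q.E.D.

\medskip
Equation (\ref{red}) is a quasilinear wave system with diagonal principal part, and the standard local theory applies \cite{CB,H}. In particular the norms in (\ref{jets}) remain finite and continuous on bounded time intervals. To see this one uses the energy of $\hat\nabla^Nh$ with the weight $\langle x\rangle^{N+3/4}$, which is shared by all derivatives of top order, and recovers the lower orders by integration in $t$.

For $T>0$ let
$$\cD_T=\{0\leq t\leq2T,\ t^2-r^2\leq T^2\}\subset\R^{1+n},\qquad \Sigma_t=\{x:(t,x)\in\cD_T\}.$$
The set $\cD_T$ contains the Minkowski past, in $t\geq0$, of each of its points. Its upper boundary has slope at most $\sqrt3/2$. Each $\Sigma_t$ has the form $\{r\geq r_0\}$ with $r_0\leq t$. We write $\|\cdot\|_t$ for the norm of $L^2(\Sigma_t)$.

In the next three lemmas we assume that the solution exists on $\cD_T\times K$, that $\epsilon$ is small, and that
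\begin{equation}\label{boot}
|z|_{N_0}+B_{N_0}\leq\sqrt\epsilon,\qquad \|\mu M_N\|_t\leq\frac{\epsilon}{(1+t)^{17/16}},\qquad \|\mu M_{N-1}\|_t\leq\frac{\epsilon}{(1+t)^{9/8}} .
\end{equation}
The constants will not depend on $T$ or $\epsilon$.

\subsection{Energy estimates}

Let ${\bf H}_s$ be the hyperboloid $t=\sqrt{s^2+r^2}$.

\begin{lemma}\label{energy}
For $0\leq t\leq2T$ and $0<s\leq T$,
\begin{equation}\label{en}
\|\mu B_N\|_t\leq C\epsilon,\qquad \int_{{\bf H}_s\cap\cD_T}\frac{t-r}{t}\,B_{N-1}^2\,dx\leq C\epsilon^2 .
\end{equation}
\end{lemma}

\noindent{\it Proof:} Let $V,U$ be as in Lemma \ref{evolution}. In this proof $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(K)$. Put
$$\Theta=V-U=Z^Iz+\Lambda^jZ^I\Psi(z).$$
We have $Lz=0$ and $\p\Psi(z)=D\Psi(z)\p z$, with $D\Psi(0)=0$. Hence
\begin{equation}\label{theta}
\|L\p\Theta\|\leq CM_N,\qquad \|\nabla\p\Theta\|\leq C(B_N+M_N).
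\end{equation}
Define
$$\cJ^0=\|\p V\|^2+\langle LU,U\rangle,\qquad \cJ^i=-2\langle\p_iV,\p_tV\rangle .$$
The vector $(\cJ^i)$ has length at most $\cJ^0$. Since $U\perp\cH$, (\ref{gap}) shows that the sum of $\cJ^0$ over $|I|+j\leq m$ is comparable to $B_m^2$. A direct computation gives
\begin{equation}\label{flat}
-2\langle\Box V-LU,\p_tV\rangle=\p_\alpha\cJ^\alpha+2\langle U,L\p_t\Theta\rangle ,
\end{equation}
and the last term is $O(M_NB_N)$ by (\ref{theta}).

For the quasilinear terms we use the pointwise identities
\begin{eqnarray*}
2q^{\alpha\beta}\p_\alpha\p_\beta V\cdot\p_tV&=&q^{\alpha\beta}\big[2\p_\alpha(\p_\beta V\cdot\p_tV)-\p_t(\p_\alpha V\cdot\p_\beta V)\big],\\
2\nabla_A\p_\alpha V\cdot\p_tV&=&\nabla_A(\p_\alpha V\cdot\p_tV)+\p_\alpha(\nabla_AU\cdot\p_tV)-\p_t(\nabla_AU\cdot\p_\alpha V)\\
&&+\nabla_A\p_\alpha\Theta\cdot\p_tV-\nabla_A\p_t\Theta\cdot\p_\alpha V,\\
2q^{AB}\nabla_A\nabla_BU\cdot\p_tV&=&q^{AB}\big[2\nabla_A(\nabla_BU\cdot\p_tV)-\p_t(\nabla_AU\cdot\nabla_BU)\\
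&&\qquad-2\nabla_BU\cdot\nabla_A\p_t\Theta\big].
\end{eqnarray*}
Multiply the second by $2q^{\alpha A}$, integrate all three over $K$, and move $q$ inside the derivatives. The tensors $q,\p q,\nabla q$ are bounded pointwise by $C(|z|_{N_0}+B_{N_0})$. With (\ref{theta}), we obtain
$$-2\langle\cA(V,U),\p_tV\rangle=\p_\alpha\tilde\cJ^\alpha+O(M_NB_N),\qquad |\tilde\cJ|\leq C(|z|_{N_0}+B_{N_0})\,\cJ^0 .$$
Together with (\ref{top}) and (\ref{flat}), this yields $|\p_\alpha(\cJ^\alpha+\tilde\cJ^\alpha)|\leq CM_NB_N$.

The weight $\mu^2$ is a nondecreasing function of $r-t$, so $\cJ^\alpha\p_\alpha\mu^2\leq0$. Also $|\p\mu^2|\leq C\mu^2$, so $|\tilde\cJ^\alpha\p_\alpha\mu^2|\leq C\mu^2M_NB_N$. Hence
$$\p_\alpha\big(\mu^2(\cJ^\alpha+\tilde\cJ^\alpha)\big)\leq C\mu^2M_NB_N .$$
Integrate over $\cD_T\cap\{t\leq t_1\}$. The flux through the curved part of the boundary is at least $(1-\frac{\sqrt3}2-C\sqrt\epsilon)\mu^2\cJ^0\geq0$. Summing over $|I|+j\leq N$ and using Lemma \ref{data}, we get
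$$\|\mu B_N\|_{t_1}^2\leq C\epsilon^2+C\int_0^{t_1}\|\mu M_N\|_t\|\mu B_N\|_t\,dt .$$
The first estimate follows from (\ref{boot}).

For $|I|+j\leq N-1$, (\ref{low}) and (\ref{flat}) give $|\p_\alpha\cJ^\alpha|\leq CM_NB_N$. The integral of this over $\cD_T$ is at most $C\epsilon^2$. Integrate $\p_\alpha\cJ^\alpha$ over $\cD_T\cap\{t^2-r^2\leq s^2\}$. The flux through $t=2T$ is nonnegative, and the flux through ${\bf H}_s$ is $\cJ^0-\frac{x_i}t\cJ^i\geq\frac{t-r}t\cJ^0$. The second estimate follows. Q.E.D.

\subsection{Estimates for the harmonic part}

The energy controls $z$ only through Hardy's inequality, which for $n=4$ would lead to errors of size $t^{-1}$. The second estimate below gains a power of $t$ away from the light cone.

\begin{lemma}\label{harmonic}
For $0\leq t\leq 2T$,
\begin{equation}\label{hardy}
\|\mu\nu^{-1}|z|_N\|_t\leq C\epsilon,
\end{equation}
\begin{equation}\label{gain}
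\|\nu^{1/4}|\p z|_{N-1}\|_t+\|\nu^{-3/4}|z|_{N-1}\|_t+\|\rho^{-3/4}|z|_N\|_t\leq C\epsilon(1+t)^{1/8}.
\end{equation}
\end{lemma}

\noindent{\it Proof:} Let $f=Z^Iz$ with $|I|\leq N$. By Lemmas \ref{data} and \ref{energy}, $\langle x\rangle^{-1/4}f\in L^2(\Sigma_t)$. Integrating $\p_r(r^{n-1}\nu^{1/2}|f|^2)$ over $r\geq t$ and applying Cauchy-Schwarz gives
\begin{equation}\label{hout}
\int_{r\geq t}\nu^{-1/2}|f|^2dx+\int_{r=t}|f|^2d\sigma\leq C\int_{r\geq t}\nu^{3/2}|\p_rf|^2dx\leq C\epsilon^2 .
\end{equation}
For $\theta=0$ or $\frac14$, integrate $\p_r(r^{n-1}\nu^{2\theta-1}|f|^2)$ over $r_0\leq r\leq t$. There $\p_r\nu=-1$, and the boundary term at $r_0$ has a favorable sign. We get
\begin{equation}\label{hin}
\int_{r_0\leq r\leq t}\nu^{2\theta-2}|f|^2dx\leq C\int_{r_0\leq r\leq t}\nu^{2\theta}|\p_rf|^2dx+C\int_{r=t}|f|^2d\sigma .
\end{equation}
Taking $\theta=0$ proves (\ref{hardy}).

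For (\ref{gain}), consider first a free wave $\zeta$ whose data at a time $t'$ are supported where $\rho\leq2R$, and let $e=\|\p\zeta(t')\|_{L^2}$. Conservation of energy gives, for $t\geq t'$,
$$\|\p\zeta\|_{L^2}+\|\rho^{-1}Z\zeta\|_{L^2}\leq Ce .$$
Let $S=t\p_t+x\cdot\p_x$. For $n\geq3$ the conserved conformal energy is comparable to the sum of the squared $L^2$ norms of $\zeta$, of $S\zeta$, and of the rotations and boosts of $\zeta$ \cite{K2}, \cite[\S 6.3]{H}. By the Poincar\'e inequality it is at most $CR^2e^2$ at time $t'$. Since $\nu|\p\zeta|\leq C(|S\zeta|+\sum_Z|Z\zeta|)$, we find
$$\|\nu\p\zeta\|_{L^2}+\|Z\zeta\|_{L^2}\leq CRe .$$
H\"older's inequality between these two bounds gives
\begin{equation}\label{piece}
\|\nu^{1/4}\p\zeta\|_{L^2}+\|\rho^{-3/4}Z\zeta\|_{L^2}\leq CR^{1/4}e .
\end{equation}

Now let $\zeta=Z^Iz$ with $|I|\leq N-1$. Applying $\Pi$ in (\ref{low}) gives $\Box\zeta=G$ with $|G|\leq CM_{N-1}$. Extend $G$ by zero outside $\cD_T$, which does not change $\zeta$ in $\cD_T$. Use Duhamel's formula, and split the data and each $G(t')$ into dyadic pieces supported where $R/2\leq\rho\leq2R$.

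By Lemma \ref{data}, the pieces of the data have $e\leq C\epsilon R^{-3/4}$. The nonzero pieces of $G(t')$ have $R\geq(1+t')/2$, and on their support $\mu\geq C^{-1}(R/(1+t'))^{3/4}$. So they have
$$e\leq C\Big(\frac{1+t'}R\Big)^{3/4}\|\mu G\|_{t'} .$$
Summing (\ref{piece}) over $R$ and using (\ref{boot}), we obtain
$$\|\nu^{1/4}\p\zeta\|_t+\|\rho^{-3/4}Z\zeta\|_t\leq C\epsilon+C\int_0^t(1+t')^{1/4}\|\mu M_{N-1}\|_{t'}\,dt'\leq C\epsilon(1+t)^{1/8}.$$
This bounds the first term of (\ref{gain}). The second is then bounded by (\ref{hout}) and (\ref{hin}) with $\theta=\frac14$. The third is bounded by the second together with the estimate for $Z\zeta$. Q.E.D.

\subsection{Decay estimates}

\begin{lemma}\label{pointwise}
On $\cD_T$,
\begin{equation}\label{decay}
B_{N_0}\leq C\epsilon\rho^{-\frac{n-1}2}\cdot\begin{cases}\nu^{-1/2}&r\leq t,\\ \nu^{-3/4}&r\geq t,\end{cases}
\qquad\quad |z|_{N_0}\leq C\epsilon\rho^{-\frac{n-1}2+\frac38}.
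\end{equation}
\end{lemma}

\noindent{\it Proof:} We apply Sobolev inequalities to functions with values in the Hilbert spaces $H^j(K)$. At most $n$ derivatives are lost, and $N_0+n=N-1$.

If $r\leq1$ and $t\leq3$, we use the usual Sobolev inequality on $\Sigma_t$. If $r\geq\max(1,t-2)$, the Sobolev inequalities on the sphere and on an interval give
$$r^{n-1}|f(t,x)|^2\leq C\sum_{|J|\leq n}\int_{r\leq|x'|\leq r+1}|Z^Jf(t,x')|^2dx' .$$
By (\ref{en}) and (\ref{hardy}), $B_{N_0}\leq C\epsilon\rho^{-\frac{n-1}2}\mu^{-1}$ and $|z|_{N_0}\leq C\epsilon\rho^{-\frac{n-1}2}\nu^{1/4}$ in this region, which implies (\ref{decay}).

It remains to treat $u:=t-r\geq2$. Let $s^2=t^2-r^2$, so that $s\leq T$. Let $\Omega$ be the part of ${\bf H}_s$ over the ball $|x'|\leq t/2$ if $r\leq t/2$, and over the ball $|x'-x+\frac t{4r}x|\leq t/4$ otherwise. In the first case $t'\leq2s/\sqrt3$ on $\Omega$, and in the second $t'\leq t$. So $\Omega\subset\cD_T$. Moreover $t/2\leq t'\leq2t$ and $u/2\leq t'-r'\leq4u$ on $\Omega$. In the coordinates $x'$ on ${\bf H}_s$, the boosts are $t'\p/\p x'_i$. After rescaling the ball to unit size, the Sobolev inequality reads
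\begin{equation}\label{sob}
|f(t,x)|^2\leq Ct^{-n}\sum_{|J|\leq n}\int_\Omega|Z^Jf|^2dx' .
\end{equation}
With the second estimate in (\ref{en}), this gives $B_{N_0}^2\leq C\epsilon^2t^{1-n}u^{-1}$.

For $z$ we average in time. If $(t',x')\in\Omega$, then
$$|f(t',x')|^2\leq C\int_{t'-u/4}^{t'}\big(u^{-1}|f|^2+u|\p_tf|^2\big)(t'',x')\,dt'' .$$
This segment lies in $\cD_T$, and on it $\nu$ is comparable to $u$ and $t/4\leq t''\leq2t$. Integrating in $x'$ and using (\ref{gain}), we find
\begin{eqnarray*}
\int_\Omega|z|_{N-1}^2dx'&\leq& Cu^{1/2}\int_{t/4}^{\min(2t,2T)}\big(\|\nu^{-3/4}|z|_{N-1}\|_{t''}^2+\|\nu^{1/4}|\p z|_{N-1}\|^2_{t''}\big)\,dt''\\
&\leq& C\epsilon^2u^{1/2}t^{5/4}.
\end{eqnarray*}
Since $u\leq t$, (\ref{sob}) gives $|z|_{N_0}^2\leq C\epsilon^2t^{-n+7/4}$, as required. Q.E.D.

\subsection{Long-time existence}

\begin{theorem}\label{global}
Under the hypotheses of Theorem \ref{main}, the solution of (\ref{red}) exists for all $t\geq0$ and satisfies (\ref{decay}).
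\end{theorem}

\noindent{\it Proof:} We show that (\ref{boot}) improves itself. Since $n\geq4$, Lemma \ref{pointwise} gives
$$|z|_{N_0}+B_{N_0}\leq C\epsilon(1+t)^{-9/8}.$$
This improves the first assumption. With (\ref{en}), it also gives
$$\|\mu(|z|_{N_0}+B_{N_0})B_N\|_t\leq C\epsilon^2(1+t)^{-9/8}.$$

It remains to estimate $|z|_mB_{N_0}$ for $m=N-1,N$. On $r\geq t$ we have $\nu B_{N_0}\leq C\epsilon(1+t)^{-5/4}$, so by (\ref{hardy})
$$\|\mu|z|_NB_{N_0}\|_{L^2(r\geq t)}\leq C\epsilon^2(1+t)^{-5/4}.$$
On $\Sigma'_t=\Sigma_t\cap\{r\leq t\}$ we have $\mu=1$ and $\nu^{3/4}B_{N_0}\leq C\epsilon(1+t)^{-5/4}$, so by (\ref{gain})
$$\||z|_{N-1}B_{N_0}\|_{L^2(\Sigma_t')}\leq C\epsilon^2(1+t)^{-\frac54+\frac18}=C\epsilon^2(1+t)^{-9/8}.$$
At top order, Cauchy-Schwarz with (\ref{hardy}) and (\ref{gain}) gives
$$\|\nu^{-1/2}|z|_N\|_{L^2(\Sigma'_t)}\leq\|\nu^{-1}|z|_N\|_{L^2(\Sigma'_t)}^{1/2}\,\||z|_N\|_{L^2(\Sigma'_t)}^{1/2}\leq C\epsilon(1+t)^{7/16}.$$
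Since $\nu^{1/2}B_{N_0}\leq C\epsilon(1+t)^{-3/2}$, it follows that
$$\||z|_NB_{N_0}\|_{L^2(\Sigma'_t)}\leq C\epsilon^2(1+t)^{-17/16}.$$
Thus all three bounds in (\ref{boot}) hold with an extra factor $C\sqrt\epsilon$, which is less than $\frac12$ for small $\epsilon_0$.

The same computation at $t=0$, starting from Lemma \ref{data}, shows that (\ref{boot}) holds for small $T$. Let $T^*$ be the supremum of those $T$ for which the solution exists on $\cD_T\times K$ and satisfies (\ref{boot}). Suppose that $T^*<\infty$. The estimates above bound $h$ in $C^3$ by $C\epsilon$, so the upper boundary of $\cD_{T^*}\times K$ is uniformly spacelike for $g$. By the local theory the solution extends smoothly to $\cD_T\times K$ for some $T>T^*$, and (\ref{boot}) persists by continuity. This is a contradiction. Q.E.D.

\subsection{Stability of the product space-time}

\noindent{\it Proof of Theorem \ref{main}.} Apply Theorem \ref{global} in both time directions. We obtain a smooth solution $g$ of (\ref{red}) on $\R^{1+n}\times K$. Since $|h|_{N_0}\leq C(|z|_{N_0}+B_{N_0})$, the stated decay follows from (\ref{decay}) and the Sobolev inequality on $K$.

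Because $g$ is uniformly close to $\hat g$, every causal vector $v$ satisfies $|v|\leq C|dt(v)|$. The metric $dt^2+\hat\gamma$ is complete, so $\{t=0\}$ is a Cauchy hypersurface. Hence $W=0$ everywhere, and $g$ is Ricci-flat.

Along a future directed causal geodesic with affine parameter, we have $\dot t>0$. Since $\hat\nabla dt=0$, we also have $|\ddot t|\leq C|\hat\nabla g|\,\dot t^{\,2}$. Therefore
$$\Big|\frac{d}{dt}\log\dot t\,\Big|\leq C\epsilon(1+|t|)^{-9/8}.$$
So $\dot t$ is bounded, and so is the whole velocity. The geodesic is thus defined for all values of the parameter. A causally geodesically complete space-time is inextendible, so $g$ is the maximal development. Q.E.D.

\section{Applications to special holonomy}\label{app}

\noindent{\it Proof of Theorem \ref{holonomy}.} The metric $k$ is Ricci-flat, and we check the two hypotheses of Theorem \ref{main}.

\begin{itemize}
\item Step 1: Dai, Wang, and Wei \cite{DWW}, following M. Wang \cite{W}, proved that the Lichnerowicz Laplacian of a compact manifold is nonnegative if some cover carries a nonzero parallel spinor. So $k$ is linearly stable.

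\item Step 2: Ammann, Kr\"oncke, Weiss, and Witt \cite{AKWW} proved that, on a closed connected oriented manifold, the metrics with a parallel spinor on the universal cover have a smooth premoduli space, and that all their infinitesimal Einstein deformations are integrable. That is, every trace-free and divergence-free $\phi_0\in\ker L_k$ is the velocity of a smooth Ricci-flat curve $k_\lambda$ starting at $k$. By the first paragraph of the proof of Lemma \ref{curve}, a general element of $\ker L_k$ is $ck+\phi_0$ with $c$ constant. It is the velocity of $(1+c\lambda)k_\lambda$. So $k$ is integrable.

\item Step 3: The universal cover of a compact Ricci-flat K\"ahler manifold has holonomy in the special unitary group, and hence carries a parallel spinor. This gives the examples in the statement. Q.E.D.
\end{itemize}

The theorem applies equally to fibres of holonomy $G_2$ or ${\rm Spin}(7)$, and to products of all these with flat tori, provided $n\geq4$.

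\begin{remark}
{\rm There are many data satisfying (\ref{small}), with no symmetry. Let $\gamma'$ be a small compactly supported perturbation of $\hat\gamma$. By Hardy's inequality in $x$, the conformal Laplacian of $\gamma'$ is coercive. So there is a conformal factor $v$, close to $1$ and tending to $1$, which makes $\gamma'$ scalar-flat. Outside a compact set $v$ is harmonic for $\hat\gamma$. Its average over $K$ is therefore a Euclidean harmonic function $1+O(r^{2-n})$, and the remainder decays exponentially. The resulting metric, with $\kappa=0$, satisfies (\ref{small}).}
\end{remark}

\begin{remark}
{\rm Theorem \ref{family} and Lemma \ref{evolution} hold for every $n$. The assumption $n\geq4$ is used in two places: the mass term must have finite weighted energy, and the rate $t^{-(n-1)/2}$ must be integrable. Both fail for $n=3$. There one would have to combine the decomposition $g=\Phi(z)+w$ with the weak null structure of \cite{LR,HSW}, which we have not done.}
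\end{remark}

\end{document}
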